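# Instance Optimality of Adaptive Finite Elements via Maximum Marking: An Analysis Without Interior Nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximum marking is the classical refinement rule of the adaptive finite element method (AFEM): it bisects every element whose error indicator is at least $\mu$ times the largest one. We prove that this rule, unmodified and with one bisection per marked element, is instance optimal for the diffusion equation. In every dimension, for every polynomial degree and every $\mu\in(0,1]$, each computed mesh has total error no larger than that of any conforming bisection mesh made with a fixed fraction of its bisections. Instance optimality of maximum marking was previously known for a modified rule in two dimensions. The proof adapts the counting of unselected support indices from the analysis of generalized orthogonal matching pursuit. Its main new tool is an $\ell_q$ maximal inequality, with $q>2$, for error indicators along arbitrary nested meshes.

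## I. Introduction

The adaptive finite element method (AFEM) is a greedy algorithm for solving partial differential equations. In the model case, the task is to approximate the function $u\in H^1_0(\Omega)$ with

$$a(u,v):=\int_\Omega \mathbf A\nabla u\cdot\nabla v=\int_\Omega fv\qquad\text{for all }v\in H_0^1(\Omega).\tag{1}$$

Here $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded polyhedral Lipschitz domain and $f\in L^2(\Omega)$. The initial simplicial mesh $\mathcal T_0$ is conforming and satisfies the usual matching condition for newest vertex bisection [1, Section 4]. The matrix $\mathbf A$ is symmetric, positive definite, and constant on each element of $\mathcal T_0$.

Let $\mathbb T$ be the set of conforming bisection refinements of $\mathcal T_0$. For $\mathcal T\in\mathbb T$, let $V(\mathcal T)\subset H_0^1(\Omega)$ be the Lagrange space of degree $p\ge1$, and let $u_{\mathcal T}$ be the Galerkin solution. The algorithm is driven by the residual indicators

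$$\eta(v,T)^2=h_T^2\|f+\operatorname{div}\mathbf A\nabla v\|_{L^2(T)}^2+h_T\|J(v)\|_{L^2(\partial T\cap\Omega)}^2,\tag{2}$$

where $h_T=|T|^{1/d}$ and $J(v)$ is the jump of the normal component of $\mathbf A\nabla v$. Accuracy is measured by the total error

$$E(\mathcal T)^2=a(u-u_{\mathcal T},u-u_{\mathcal T})+\sum_{T\in\mathcal T}\operatorname{osc}(T)^2,\qquad \operatorname{osc}(T)=h_T\min_{w\in\mathbb P_{p-1}}\|f-w\|_{L^2(T)}.\tag{3}$$

Table I gives the algorithm with maximum marking, which goes back to [2], [3].

**Table I. AFEM with maximum marking**

| | |
|---|---|
| **Input** | mesh $\mathcal T_0$, parameter $\mu\in(0,1]$ |
| **For** $k=0,1,\dots$ | |
| Solve | Compute $u_{\mathcal T_k}$. |
| Estimate | Set $\eta_k(T)=\eta(u_{\mathcal T_k},T)$ and $m_k=\max_{T\in\mathcal T_k}\eta_k(T)$. Stop if $m_k=0$. |
| Mark | Set $M_k=\{T\in\mathcal T_k:\eta_k(T)\ge\mu m_k\}$. |
| Refine | Let $\mathcal T_{k+1}$ be the coarsest conforming refinement of $\mathcal T_k$ in which all $T\in M_k$ are bisected. |

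The complexity theory of AFEM has mostly concerned a different rule, the bulk criterion of Dörfler [4], [5]. Optimality was first obtained with an added coarsening step [6]. Optimal algebraic rates without coarsening followed for small bulk parameters [7], [8], and recently for every bulk parameter below one [9].

Less is known about maximum marking. Plain convergence was proved in [10]. Diening, Kreuzer and Stevenson [11] proved *instance optimality*: up to a constant, each computed mesh is as accurate as every mesh with a fixed fraction of its refinements. Their theorem and its extensions [12], [13] are two-dimensional. They also change the rule, by adding to each indicator those of all edges that must be bisected along with it.

Li [14] records both rate and instance optimality beyond two dimensions as open, and proves optimal algebraic rates for the standard rule and Poisson's equation in any dimension. As we understand that work, the optimal rate uses the *interior node property*, which requires several bisections of each marked element, and the rate is nearly optimal otherwise. The difficulty with a single bisection is that it need not reduce the error at all [5].

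This paper settles the instance optimality problem for the algorithm of Table I. We show that there is a constant $C$, independent of $f$ and $k$, such that for all $\mathcal T\in\mathbb T$,

$$\#\mathcal T_k-\#\mathcal T_0\ge C\,(\#\mathcal T-\#\mathcal T_0)\quad\Longrightarrow\quad E(\mathcal T_k)\le E(\mathcal T).\tag{4}$$

This goes beyond earlier work in two respects.

i) Compared with [11]–[13], the marking rule is unmodified and the dimension is arbitrary.

ii) Compared with [14], the guarantee holds mesh by mesh and assumes no approximation class. It implies optimal rates, with no logarithmic loss and no interior node property.

The strategy comes from the analysis of generalized orthogonal matching pursuit (gOMP) by Wang, Kwon, Li and Shim [15], which builds on Zhang [16]. That analysis tracks the set $\Gamma^k$ of support indices not yet selected. A large drop of the residual forces many of them to be selected, so the iterations can be charged to the decrease of $\#\Gamma^k$. We let the bisections of a competing mesh play the role of the support. The guaranteed decrease of the residual in each gOMP step has no counterpart here, and we replace it by a maximal inequality.

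We use the following notation.

- $\mathbb F$ is the forest of all simplices obtainable from $\mathcal T_0$ by bisection. For $T\in\mathbb F$, $g(T)$ is its generation and $x_T$ is the midpoint of its refinement edge.
- $\mathcal B(\mathcal T)\subset\mathbb F$ is the set of simplices bisected in producing $\mathcal T$, so $\#\mathcal B(\mathcal T)=\#\mathcal T-\#\mathcal T_0$. We write $\mathcal T\le\mathcal T'$ if $\mathcal B(\mathcal T)\subset\mathcal B(\mathcal T')$.
- In a given mesh, $\omega_T$ is the union of the elements touching $T$. The open ball with center $x$ and radius $r$ is $B(x,r)$.
- $\|\cdot\|_G$ is the norm of $L^2(G)$, $\|\cdot\|_a$ is the energy norm, and $P_{\mathcal T}$ is the $a$-orthogonal projection onto $V(\mathcal T)$. Functions in $H_0^1(\Omega)$ are extended by zero.
- $|v|_T$ is the seminorm obtained by putting $f=0$ in (2).
- Unless stated otherwise, constants depend only on $\mathcal T_0$, $\mathbf A$ and $p$. This includes those hidden in $\lesssim$ and $\simeq$.

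Section II states the results, Section III gives the counting argument, and Section IV concludes. The maximal inequality is proved in the appendices.

## II. Adaptive Approximation with Maximum Marking

### A. Main Results

The results hold for any marking rule that satisfies

$$M_k\neq\emptyset,\qquad \sum_{T\in M_k}\eta_k(T)^2\ge\mu^2m_k^2\,\#M_k\tag{5}$$

whenever $m_k>0$. The rule in Table I does. If the algorithm stops at step $k$, we put $\mathcal T_j=\mathcal T_k$ and $M_j=\emptyset$ for $j\ge k$. We write $E_k=E(\mathcal T_k)$, and $q\in(2,3]$ denotes the exponent of Theorem 3 below.

The first theorem bounds the remaining work by the number of bisections of a competing mesh that are still missing.

**Theorem 1.** *There are constants $C_1,C_2$ with the following property. Let $\mathcal T_*\in\mathbb T$ and $\Gamma^k=\mathcal B(\mathcal T_*)\setminus\mathcal B(\mathcal T_k)$. Under (5), for every $k\ge0$,*

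$$\sum_{j\ge k:\ E_j>C_1E(\mathcal T_*)}\#M_j\ \le\ C_2\,\mu^{-q}\,\#\Gamma^k.\tag{6}$$

Section III contains the proof. The case $k=0$ leads to (4).

**Theorem 2 (Instance optimality).** *There is a constant $C_0$ such that, under (5), $E(\mathcal T_k)\le E(\mathcal T)$ for all $k\ge0$ and $\mathcal T\in\mathbb T$ with*

$$\#\mathcal T_k-\#\mathcal T_0\ge C_0\,\mu^{-q}\,(\#\mathcal T-\#\mathcal T_0).$$

*Proof.* See Appendix A. ∎

Both theorems rest on the next one, which involves no marking rule.

**Theorem 3 (Maximal inequality).** *There is $q\in(2,3]$ such that every sequence $\mathcal S_0\le\mathcal S_1\le\cdots$ in $\mathbb T$ satisfies*

$$\sum_{T\in\bigcup_j\mathcal S_j}\ \sup_{j:\,T\in\mathcal S_j}\eta(u_{\mathcal S_j},T)^q\ \lesssim\ \sum_{K\in\mathcal S_0}\eta(u_{\mathcal S_0},K)^q.\tag{7}$$

*Proof.* See Appendix B. ∎

**Remark 1 (Meaning of the maximal inequality).** The indicator of an element changes when the mesh is refined elsewhere. An element can therefore be marked during a temporary peak, with no gain in accuracy. Inequality (7) bounds all these peaks together, although they occur at different times. Its constant does not depend on the length of the sequence.

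**Remark 2 (Other marking rules).** Condition (5) holds for any nonempty subset of the set $M_k$ in Table I. It also holds, with $\mu=S^{-1/2}$, when the $S$ largest indicators are marked, which is the selection rule of gOMP.

**Remark 3 (Origin of the tools).** The lower restricted isometry bound in [15] is replaced by Veeser's theorem [17]. We apply it to a common coarsening of two meshes, in the spirit of the lower diamond estimate of [11]. The proof of Theorem 3 uses four known devices:

- the dyadic chaining of Menshov, Paley and Zygmund, as in Christ and Kiselev [18];
- discrete Caccioppoli estimates [19], with Widman's hole-filling argument;
- low-rank approximation of harmonic functions, as in the theory of hierarchical matrices [20], [21];
- the derivation of geometric decay from tail summability [22].

Theorem 2 transfers the decay of the best possible error to the algorithm. Let $\sigma(N)=\min\{E(\mathcal T):\#\mathcal T-\#\mathcal T_0\le N\}$ and $N_k=\#\mathcal T_k-\#\mathcal T_0$.

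**Corollary 4 (Convergence rates).** *Under (5), $E_k\le\sigma(\mu^qN_k/C_0)$ for all $k$. In particular, if $\sigma(N)\le DN^{-t}$ for some $t>0$ and all $N>0$, then $E_k\le D(C_0\mu^{-q})^tN_k^{-t}$ whenever $N_k>0$.*

### B. Scope of the Results

As in [11], optimality refers to the total error. This equals the energy error if $f$ is a piecewise polynomial of degree $p-1$ on $\mathcal T_0$. We assume exact Galerkin solutions and count elements rather than arithmetic operations. We do not claim (7) for $q=2$, and we have not optimized the constants.

## III. Proof of Theorem 1

### A. Preliminaries

We use the following published facts.

**Bisection** [1], [6]. For each $n$, the simplices of generation $n$ form a conforming mesh $\mathcal U_n$. The forest is shape regular, with $h_T\simeq\operatorname{diam}T\simeq2^{-g(T)/d}$. Hence an element of a mesh touches boundedly many others, all of comparable size. By comparing volumes, for $h\lesssim r$ there are $O((r/h)^d)$ simplices $T\in\mathbb F$ with $h_T\simeq h$ and $x_T$ in a given ball of radius $r$. For arbitrary marked sets, the refinement step satisfies

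$$\#\mathcal T_k-\#\mathcal T_0\lesssim\sum_{j<k}\#M_j.\tag{8}$$

**A posteriori estimates** [8], [23]. For $\mathcal T\le\mathcal T'$,

$$\sum_{T\in\mathcal T}\eta(u_{\mathcal T},T)^2\simeq E(\mathcal T)^2,\tag{9}$$

$$0\le E(\mathcal T)^2-E(\mathcal T')^2\lesssim\sum_{T\in\mathcal T\setminus\mathcal T'}\eta(u_{\mathcal T},T)^2.\tag{10}$$

Estimate (10) combines Galerkin orthogonality, the localized upper bound [8, Lemma 3.6], and $\operatorname{osc}(T)\le\eta(u_{\mathcal T},T)$.

**Localization of the best error** [17]. Put $e(T)^2=\min_{w\in\mathbb P_p}\|\nabla(u-w)\|_T^2+\operatorname{osc}(T)^2$. Then

$$E(\mathcal T)^2\simeq\sum_{T\in\mathcal T}e(T)^2.\tag{11}$$

**Inverse and bubble function estimates** [23]. For $T\in\mathcal T$, let $\Psi(T,\mathcal T)$ be the set of $\psi\in H_0^1(\Omega)$ that vanish outside $\omega_T$ and satisfy $\|\nabla\psi\|_\Omega+h_T^{-1}\|\psi\|_\Omega\le1$. For $v\in V(\mathcal T)$,

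$$\sum_{T\in\mathcal T}|v|_T^2\lesssim\|v\|_a^2,\tag{12}$$

$$|v|_T\lesssim\sup_{\psi\in\Psi(T,\mathcal T)}a(v,\psi)\lesssim\sum_{K\in\mathcal T,\ K\subset\omega_T}|v|_K.\tag{13}$$

**Scott–Zhang projection** [24]. There is a linear projection $\Pi:H_0^1(\Omega)\to V(\mathcal T)$ such that, for $1\le s\le2$ and $K\in\mathcal T$,

$$h_K^{-1}\|v-\Pi v\|_{L^s(K)}+\|\nabla(v-\Pi v)\|_{L^s(K)}\lesssim\|\nabla v\|_{L^s(\omega_K)}.\tag{14}$$

If $v$ is continuous and is a polynomial of degree at most $p$ on each element in $\omega_K$, then $\Pi v=v$ on $K$. Given $\mathcal T'\ge\mathcal T$, one can choose $\Pi$ so that $\Pi v=v$ on every element of $\mathcal T\cap\mathcal T'$ for all $v\in V(\mathcal T')$; see the proof of [8, Lemma 3.6].

We also need the reduction of indicators under bisection. Let $v\in V(\mathcal T)$, and let $T\in\mathbb F$ be contained in an element of $\mathcal T$. The flux of $v$ does not jump between the children $T_1,T_2$ of $T$, so

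$$\eta(v,T_1)^2+\eta(v,T_2)^2\le2^{-1/d}\eta(v,T)^2.\tag{15}$$

Summing over generations gives

$$\sum_{T\in\mathbb F,\ T\subset K}\eta(v,T)^2\lesssim\eta(v,K)^2\qquad(K\in\mathcal T).\tag{16}$$

Both estimates also hold for $|v|_T$.

The next proposition records two standard properties of bisection meshes in the form we use.

**Proposition 5.**

*i) A finite set $\mathcal B\subset\mathbb F$ equals $\mathcal B(\mathcal T)$ for some $\mathcal T\in\mathbb T$ if and only if, with each $T$, it contains the parent of $T$ (if any) and all $T'$ with $g(T')=g(T)$ and $x_{T'}=x_T$.*

*ii) If $T$ and $K$ belong to the same mesh in $\mathbb T$, then $\operatorname{diam}K\lesssim h_T+\operatorname{dist}(x_T,K)$.*

*Proof.* See Appendix F. ∎

By i), the union and the intersection of $\mathcal B(\mathcal T)$ and $\mathcal B(\mathcal T')$ define meshes $\mathcal T\vee\mathcal T'$ and $\mathcal T\wedge\mathcal T'$ in $\mathbb T$.

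### B. Outline of Proof

Fix $\mathcal T_*$ and write $E_*=E(\mathcal T_*)$. The proof compares two estimates for the largest indicator. The first says that it cannot stay large while many elements are marked. For all $k\ge0$ and $\tau>0$,

$$\sum_{j\ge k:\ m_j\ge\tau}\#M_j\lesssim\mu^{-q}\,\frac{E_k^2}{\tau^2}.\tag{17}$$

The second says that it must be large if the error later drops while few missing bisections are made. There is $C_3\ge1$ such that, for all $j\le l$,

$$E_j^2\le C_3\Big(m_j^2\,\#(\Gamma^j\setminus\Gamma^l)+E_l^2+E_*^2\Big).\tag{18}$$

We first deduce Theorem 1 from these estimates.

By (17), $m_j\to0$. Applying (10) to $\mathcal T_j\le\mathcal T_j\vee\mathcal U_n$ gives

$$E_j^2\le E(\mathcal U_n)^2+Cm_j^2\,\#\mathcal B(\mathcal U_n).$$

Since $E(\mathcal U_n)\to0$, it follows that $E_j\to0$.

Put $\kappa=(4C_3)^{-1/2}$ and $C_1=1/\kappa$. Let $k_0=k$, and let $k_{i+1}$ be the first index after $k_i$ with $E_{k_{i+1}}\le\kappa E_{k_i}$. Define

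$$n_i=\#\Gamma^{k_i}-\#\Gamma^{k_{i+2}}.$$

Suppose that $k_i\le j<k_{i+1}$ and $E_j>C_1E_*$. Then $E_j\ge\kappa E_{k_i}>0$, and both $E_{k_{i+2}}$ and $E_*$ are at most $\kappa E_j$. Taking $l=k_{i+2}$ in (18) and absorbing these two terms, we obtain $E_j^2\le2C_3m_j^2n_i$. Hence $n_i\ge1$ and

$$m_j^2\ge\tau_i^2:=\frac{\kappa^2E_{k_i}^2}{2C_3n_i}.$$

Now apply (17) with starting index $k_i$ and threshold $\tau_i$. It shows that the sum of $\#M_j$ over all such $j$ is at most $C\mu^{-q}n_i$. The sets $\Gamma^j$ decrease, so $\sum_in_i\le2\,\#\Gamma^k$. This proves (6), once (17) and (18) are established.

### C. Proof of (17)

Fix an index $l\ge k$. A simplex is marked at most once. By (5), Jensen's inequality, Theorem 3 for the sequence $(\mathcal T_j)_{j\ge l}$, and (9),

$$\mu^q\sum_{j\ge l}m_j^q\,\#M_j\le\sum_{j\ge l}\sum_{T\in M_j}\eta_j(T)^q\lesssim\sum_{K\in\mathcal T_l}\eta_l(K)^q\lesssim m_l^{q-2}E_k^2.\tag{19}$$

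For $i\ge0$, let $I_i=\{j\ge k:2^i\tau\le m_j<2^{i+1}\tau\}$. If $I_i$ is nonempty, use (19) with $l=\min I_i$. This gives

$$\sum_{j\in I_i}\#M_j\lesssim\mu^{-q}(2^i\tau)^{-q}(2^{i+1}\tau)^{q-2}E_k^2\lesssim\mu^{-q}\,4^{-i}\,\frac{E_k^2}{\tau^2}.$$

Summing over $i$ yields (17). Monotonicity of $m_j$ is not needed. ∎

### D. Proof of (18)

Every element of $\mathcal T_l\wedge\mathcal T_*$ belongs to $\mathcal T_l$ or to $\mathcal T_*$. By (11),

$$E(\mathcal T_l\wedge\mathcal T_*)^2\lesssim E_l^2+E_*^2.$$

The finer mesh $\mathcal T'=\mathcal T_j\vee(\mathcal T_l\wedge\mathcal T_*)$ obeys the same bound. Moreover,

$$\mathcal T_j\setminus\mathcal T'\subset\mathcal B(\mathcal T')\setminus\mathcal B(\mathcal T_j)=\Gamma^j\setminus\Gamma^l.$$

Thus (10) gives $E_j^2-E(\mathcal T')^2\lesssim m_j^2\,\#(\Gamma^j\setminus\Gamma^l)$, and (18) follows. ∎

## IV. Conclusion

We have shown that the classical maximum strategy is instance optimal for problem (1) in every dimension, for every polynomial degree and every marking parameter. It needs no modified indicators, no coarsening and no interior nodes. As in the analysis of gOMP, the work is charged to the part of an optimal support that the algorithm has yet to select. The maximal inequality holds for all nested meshes, so it may also help with other rules whose individual steps need not reduce the error.

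## Appendix A. Proof of Theorem 2

We use an elementary lemma; compare [22].

**Lemma 6.** *Let $\rho_i,d_i\ge0$ satisfy $\rho_{i+1}\le\theta\rho_i+Cd_i$ and $\sum_{j\ge i}d_j^2\le C\rho_i^2$ for all $i\ge0$, where $0<\theta<1$. Then $\rho_i\le C'\vartheta^i\rho_0$, where $C'$ and $\vartheta<1$ depend only on $C$ and $\theta$.*

*Proof.* Iterating the first assumption and applying Young's convolution inequality gives $\Sigma_i:=\sum_{j\ge i}\rho_j^2\le C''\rho_i^2$ with some $C''>1$. Hence $\Sigma_{i+1}\le(1-1/C'')\Sigma_i$, and the claim follows. ∎

The case $\mathcal T=\mathcal T_0$ of Theorem 2 follows from the monotonicity of $E$. Otherwise $\#\mathcal T\lesssim\#\mathcal B(\mathcal T)$.

Let $\mathcal T^{(0)}=\mathcal T$, and obtain $\mathcal T^{(i+1)}$ by marking all elements of $\mathcal T^{(i)}$. Any mesh $\mathcal S$ can be reached from $\mathcal T_0$ by marking only members of $\mathcal B(\mathcal S)$, each at most once. Therefore (8) gives $\#\mathcal T^{(i+1)}\lesssim\#\mathcal T^{(i)}$.

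Let $\rho_i$ be the $\ell_2$-norm of the indicators on $\mathcal T^{(i)}$, and let $d_i=\|u_{\mathcal T^{(i+1)}}-u_{\mathcal T^{(i)}}\|_a$. The first assumption of Lemma 6 follows from (15) and (12). The second follows from Galerkin orthogonality and (9). So for a fixed, sufficiently large $i$, the mesh $\mathcal T_*=\mathcal T^{(i)}$ satisfies

$$C_1E(\mathcal T_*)\le E(\mathcal T),\qquad\#\mathcal B(\mathcal T_*)\lesssim\#\mathcal B(\mathcal T).$$

If $E_k>E(\mathcal T)$, then $E_j>C_1E(\mathcal T_*)$ for all $j\le k$. Theorem 1 and (8) then give $\#\mathcal B(\mathcal T_k)\le C\mu^{-q}\#\mathcal B(\mathcal T)$. The theorem follows with $C_0=2C$. ∎

## Appendix B. Proof of Theorem 3

By monotone convergence we may assume that the sequence of meshes is finite. Put $\mathcal A=\bigcup_j\mathcal S_j$, $P_j=P_{\mathcal S_j}$, $u_j=P_ju$, and $\eta_K=\eta(u_0,K)$ for $K\in\mathcal S_0$. For $T\in\mathcal A$, choose an index $j(T)$ that attains the supremum in (7).

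**1) Reduction by duality.** We have

$$\eta(u_{j(T)},T)\le\eta(u_0,T)+|u_{j(T)}-u_0|_T.$$

By (16), $\sum_{T\in\mathcal A}\eta(u_0,T)^q\lesssim\sum_K\eta_K^q$ for $2\le q\le3$. For the second term, (13) provides $\psi_T\in\Psi(T,\mathcal S_{j(T)})$ such that

$$|u_{j(T)}-u_0|_T\lesssim a(u_{j(T)}-u_0,\psi_T)=a(u-u_0,z_T),\qquad z_T:=P_{j(T)}\psi_T.$$

Note that $\|z_T\|_a\lesssim1$.

Let $\Pi$ be a Scott–Zhang projection for $\mathcal S_0$. Galerkin orthogonality and integration by parts give $a(u-u_0,v)=\sum_{K\in\mathcal S_0}L_K(v)$, where

$$L_K(v)=\int_K(f+\operatorname{div}\mathbf A\nabla u_0)(v-\Pi v)-\frac12\int_{\partial K\cap\Omega}J(u_0)(v-\Pi v).$$

Put $s=2d/(d+1)$, so that $d/s-d/2=1/2$. The space $W^{1,s}(K)$ embeds into $L^2(K)$ and has traces in $L^2(\partial K)$. Scaling and (14) give

$$|L_K(v)|\lesssim\eta_K\,h_K^{-1/2}\|\nabla v\|_{L^s(\omega_K)}\lesssim\eta_K\|\nabla v\|_{\omega_K}.\tag{20}$$

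It remains to prove

$$\sum_{T\in\mathcal A}\Big(\sum_{K\in\mathcal S_0}|L_K(z_T)|\Big)^q\lesssim\sum_{K\in\mathcal S_0}\eta_K^q.\tag{21}$$

**2) Three lemmas.** Let $\emptyset\ne R\subset\mathcal T$. We call $z\in V(\mathcal T)$ *harmonic off $R$* if $a(z,v)=0$ for every $v\in V(\mathcal T)$ that vanishes on all elements of $R$. Put

$$\delta_R(x)=\min_{T\in R}\big(h_T+|x-x_T|\big).$$

**Lemma 7.** *There is $\alpha>0$ with the following property. Let $z\in V(\mathcal T)$ be harmonic off $R$, and let $M>0$. Then there is a continuous $y\in H_0^1(\Omega)$ with $\|z-y\|_a\lesssim M^{-\alpha}\|z\|_a$ that is a polynomial of degree at most $p$ on every $K\in\mathbb F$ with $\delta_R(x_K)\ge Mh_K$.*

*Proof.* See Appendix C. ∎

We now fix $q\in(2,3]$ such that

$$d\Big(\frac12-\frac1q\Big)\le\frac\alpha3.\tag{22}$$

The other two lemmas concern the exterior energy $N_T(r)=\|\nabla z_T\|_{\mathbb R^d\setminus B(x_T,r)}$.

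**Lemma 8.** *There is an integer $\Lambda\ge4$ such that the following hold for $T\in\mathcal A$ and $r\ge h_T$.*

*i) With $U=B(x_T,\Lambda r)\setminus B(x_T,2r)$,*

$$N_T(\Lambda r)^2\lesssim\|\nabla z_T\|_U\cdot r^{-1}\min_{c\in\mathbb R}\|z_T-c\|_U.$$

*ii) There is $\tilde z\in V(\mathcal S_{j(T)})$ with $\|\tilde z\|_a\lesssim N_T(r)$ that equals $z_T$ outside $B(x_T,\Lambda r)$ and is harmonic off the set of elements contained in that ball.*

*Proof.* See Appendix D. ∎

For $n\in\mathbb Z$, let $r_n=\Lambda^{-n}$, and let $\mathcal D_n$ be the standard partition of $\mathbb R^d$ into half-open cubes of side $r_n$. We say that a linear functional $F$ on $H_0^1(\Omega)$ has *scale $r$ with constant $C_F$* if, for some set $G$ with $|G|\le C_Fr^d$,

$$|F(v)|\le C_F\,r^{-1/2}\|\nabla v\|_{L^s(G)}\qquad\text{for all }v.$$

**Lemma 9.** *There is $\gamma>0$ such that the following hold.*

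*i) If $F$ has scale $r$, then $\sum_{T\in\mathcal A}\big((r/h_T)^\gamma|F(z_T)|\big)^q\lesssim1$, with a constant that also depends on $C_F$.*

*ii) For every $n$ and every $Q\in\mathcal D_n$,*

$$\sum_{T\in\mathcal A:\ x_T\in Q,\ h_T\le r_n}\big((r_n/h_T)^\gamma N_T(r_n)\big)^q\lesssim1.$$

*Proof.* See Appendix E. ∎

**3) Contribution of one scale.** For $T\in\mathcal A$, define

$$\mathcal K_n(T)=\{K\in\mathcal S_0:\ r_{n+1}<h_K+|x_K-x_T|\le r_n\},\qquad X_n(T)=\sum_{K\in\mathcal K_n(T)}|L_K(z_T)|.$$

The simplex $T$ lies in an element of $\mathcal S_0$. By Proposition 5 ii), $\mathcal K_n(T)$ is therefore empty unless $h_T\lesssim r_n$.

For $Q\in\mathcal D_n$, put

$$Y(Q)^q=\sum_{K\in\mathcal S_0:\ h_K\le r_n,\ \operatorname{dist}(x_K,Q)\le r_n}(h_K/r_n)^{\alpha q/3}\,\eta_K^q.$$

For each $n$, a given $K$ occurs for boundedly many cubes. Summing a geometric series gives

$$\sum_n\sum_{Q\in\mathcal D_n}Y(Q)^q\lesssim\sum_K\eta_K^q.\tag{23}$$

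We claim that

$$\sum_{T\in\mathcal A:\ x_T\in Q}\big((r_n/h_T)^\gamma X_n(T)\big)^q\lesssim Y(Q)^q\qquad(Q\in\mathcal D_n).\tag{24}$$

Fix $Q$. For $x_T\in Q$, split $\mathcal K_n(T)$ into classes $\mathcal K_{n,l}(T)$, $l\ge0$, according to $2^{-l-1}r_n<h_K\le2^{-l}r_n$. Class $l$ has $O(2^{ld})$ members. Choose a constant $l_0$ so large that $\operatorname{dist}(x_T,\omega_K)\ge r_{n+1}/2$ whenever $K\in\mathcal K_{n,l}(T)$ and $l\ge l_0$.

*Classes with $l<l_0$.* As $T$ varies, all their members lie in one set of bounded cardinality that depends only on $Q$. For each such $K$ we have $\eta_K\lesssim Y(Q)$. By (20), $L_K$ is $\eta_K$ times a functional of scale $r_n$ with bounded constant. Lemma 9 i) gives (24) for this part of $X_n(T)$.

*Classes with $l\ge l_0$.* We distinguish two cases.

- If $h_T\le r_{n+3}$, take $\tilde z$ from Lemma 8 ii) with $r=r_{n+3}$. Let $R$ be the set of elements of $\mathcal S_{j(T)}$ contained in $B(x_T,r_{n+2})$, and put $b(T)=N_T(r_{n+3})$.
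- If $h_T>r_{n+3}$, take $\tilde z=z_T$. Let $R$ be the set of elements of $\mathcal S_{j(T)}$ touching $T$, and put $b(T)=1$.

In both cases $\tilde z$ is harmonic off $R$ and $\|\tilde z\|_a\lesssim b(T)$. For $K\in\mathcal K_{n,l}(T)$, we also have $\tilde z=z_T$ and $\delta_R\gtrsim r_n$ on $\omega_K$. In the first case this follows from the choice of $l_0$. In the second case $\delta_R\gtrsim h_T\gtrsim r_n$ everywhere.

Apply Lemma 7 with $M=c2^l$ for a small constant $c$. The resulting function $y_l$ is a polynomial of degree at most $p$ on every element in $\omega_K$, for all $K\in\mathcal K_{n,l}(T)$. Thus $L_K(z_T)=L_K(\tilde z-y_l)$. By (20), the bounded overlap of the patches, Hölder's inequality and (22),

$$
\begin{aligned}
\sum_{K\in\mathcal K_{n,l}(T)}|L_K(z_T)|
&\lesssim2^{-\alpha l}\,b(T)\Big(\sum_{K\in\mathcal K_{n,l}(T)}\eta_K^2\Big)^{1/2}\\
&\lesssim2^{-2\alpha l/3}\,b(T)\Big(\sum_{K\in\mathcal K_{n,l}(T)}\eta_K^q\Big)^{1/q}\\
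&\lesssim2^{-\alpha l/3}\,b(T)\,Y(Q).
\end{aligned}
$$

The sum over $l\ge l_0$ is thus at most $Cb(T)Y(Q)$.

The cube $Q$ is a union of $\Lambda^{3d}$ cubes of $\mathcal D_{n+3}$. Only boundedly many $T$ satisfy $x_T\in Q$ and $r_{n+3}<h_T\lesssim r_n$. Hence Lemma 9 ii) gives

$$\sum_{T\in\mathcal A:\ x_T\in Q,\ h_T\lesssim r_n}\big((r_n/h_T)^\gamma b(T)\big)^q\lesssim1.$$

This proves (24).

**4) Summation over scales.** Only scales $r_n\gtrsim h_T$ contribute to $\sum_nX_n(T)$. Hölder's inequality with geometric weights therefore gives

$$\Big(\sum_nX_n(T)\Big)^q\lesssim\sum_n\big((r_n/h_T)^\gamma X_n(T)\big)^q.$$

Sum over $T\in\mathcal A$, and apply (24) and then (23). This proves (21), and with it Theorem 3. ∎

## Appendix C. Proof of Lemma 7

Put $\lambda_T=2^{-g(T)/d}$, and choose $D$ with $\operatorname{diam}T\le D\lambda_T$ on $\mathbb F$. Let

$$D_0=\max\Big\{2\operatorname{diam}\Omega,\ \frac{D}{1-2^{-1/d}}\Big\},\qquad \mathcal B_i=\{T\in\mathbb F:\delta_R(x_T)\le4^iD_0\lambda_T\}\quad(i\ge0).$$

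These sets are finite and increasing, and they contain $\mathcal T_0$ and $R$.

The function $\delta_R$ is 1-Lipschitz. If $T'$ is the parent of $T$, then $|\delta_R(x_T)-\delta_R(x_{T'})|\le D\lambda_{T'}$ and $\lambda_T=2^{-1/d}\lambda_{T'}$. By the choice of $D_0$,

$$T\in\mathcal B_i\ \Rightarrow\ T'\in\mathcal B_i,\qquad\qquad T'\in\mathcal B_i\ \Rightarrow\ T\in\mathcal B_{i+1}.$$

The first implication and Proposition 5 i) show that $\mathcal B_i=\mathcal B(\mathcal G_i)$ for some $\mathcal G_i\in\mathbb T$. The second shows that every element of $\mathcal G_i$ is bisected in $\mathcal G_{i+1}$.

Let $\mathcal H_i=\mathcal T\wedge\mathcal G_i$. Then

$$R\subset\mathcal H_i\cap\mathcal T,\qquad\mathcal H_i\setminus\mathcal H_{i+1}=\mathcal H_i\setminus\mathcal T.\tag{25}$$

Define

$$y_i=P_{\mathcal H_i}z,\qquad d_i=\|y_{i+1}-y_i\|_a,\qquad\rho_i^2=\sum_{T\in\mathcal H_i\setminus\mathcal T}|y_i|_T^2.$$

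By (25), every element of $\mathcal H_{i+1}\setminus\mathcal T$ is a proper descendant of an element of $\mathcal H_i\setminus\mathcal T$. So (15) and (12) give

$$\rho_{i+1}\le2^{-1/(2d)}\rho_i+Cd_i.$$

Next, let $w=z-y_i$. Choose the Scott–Zhang projection for $\mathcal H_i$ so that $v=w-\Pi w$ vanishes on the elements of $\mathcal H_i\cap\mathcal T$. Then $a(z,v)=0$ by (25). Galerkin orthogonality, integration by parts and (14) give

$$\|w\|_a^2=a(w,v)=-a(y_i,v)\lesssim\rho_i\|w\|_a.$$

Hence $\sum_{j\ge i}d_j^2\le\|z-y_i\|_a^2\lesssim\rho_i^2$. By Lemma 6 and (12),

$$\|z-y_i\|_a\lesssim\vartheta^i\rho_0\lesssim\vartheta^i\|z\|_a.$$

The function $y_i$ is a polynomial of degree at most $p$ on every $K\notin\mathcal B_i$. There is a constant $C$ such that $\delta_R(x_K)\ge Mh_K$ and $M\ge C4^i$ imply $K\notin\mathcal B_i$. Take $y=y_i$ for the largest $i$ with $M\ge C4^i$, and take $y=0$ if $M<C$. The lemma follows with $4^{-\alpha}=\vartheta$. ∎

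## Appendix D. Proof of Lemma 8

Write $z=z_T$, $\mathcal T=\mathcal S_{j(T)}$ and $B_\rho=B(x_T,\rho)$. By Proposition 5 ii), there is $L\ge1$ such that $\omega_T\subset B_{Lh_T}$ and, for $\rho\ge h_T$, every element meeting $B_\rho$ lies in $B_{L\rho}$.

Choose a Lipschitz function $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\le1/r$ that vanishes on $B_{2Lr}$ and equals one outside $B_{3Lr}$. Let $\Lambda\ge6L^2$. An element on which $\chi\not\equiv0$ misses $B_{2r}$. An element on which $\chi\not\equiv1$ lies in $B_{\Lambda r}$. So $\chi$ is constant on every element not contained in $U$.

If $B_{3Lr}\subset\Omega$, let $c$ be the mean of $z$ over $U$. Otherwise let $c=0$. We claim that in both cases

$$r^{-1}\|z-c\|_U\lesssim\Theta:=r^{-1}\min_{c'\in\mathbb R}\|z-c'\|_U\lesssim\|\nabla z\|_U.\tag{26}$$

The last inequality is Poincaré's inequality on an annulus, which is connected because $d\ge2$.

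The first inequality needs proof only when there is a point $x\in B_{3Lr}\setminus\Omega$. Since $\Omega$ is bounded and Lipschitz, $|B(x,\rho)\setminus\Omega|\ge c_0\rho^d$ for all $\rho>0$. Thus

$$|U\setminus\Omega|\ge c_0(\Lambda r/2)^d-|B_{2r}|\ge r^d$$

once the integer $\Lambda$ is fixed large enough. As $z=0$ on $U\setminus\Omega$, we get $|c'|r^{d/2}\le\|z-c'\|_U$ for every $c'$. This implies (26).

Let $I$ be Lagrange interpolation of degree $p$ on $\mathcal T$, and define $\tilde z=c+I(\chi(z-c))$ on $\Omega$. By the choice of $c$, this function vanishes at all boundary nodes, so $\tilde z\in V(\mathcal T)$. On an element $K$,

$$\nabla\tilde z=\chi(x_K)\nabla z+\zeta,\qquad\zeta=\nabla I\big((\chi-\chi(x_K))(z-c)\big).$$

Inverse estimates give $\|\zeta\|_K\lesssim r^{-1}\|z-c\|_K$, and $\zeta=0$ on $K$ unless $K\subset U$. Hence $\|\zeta\|_\Omega\lesssim\Theta$ and $\|\tilde z\|_a\lesssim N_T(r)$.

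The function $\tilde z$ is constant on $\omega_T$, so $a(z,\tilde z)=a(\psi_T,\tilde z)=0$. Therefore

$$N_T(\Lambda r)^2\lesssim\sum_{K\in\mathcal T}\chi(x_K)\int_K\mathbf A\nabla z\cdot\nabla z=-\int_\Omega\mathbf A\nabla z\cdot\zeta\lesssim\|\nabla z\|_U\,\Theta,$$

which is i).

Finally, $\tilde z=z$ on every element not contained in $B_{\Lambda r}$. If $v\in V(\mathcal T)$ vanishes on all elements contained in that ball, then $a(\tilde z,v)=a(z,v)=a(\psi_T,v)=0$. This completes ii). ∎

## Appendix E. Proof of Lemma 9

**1) A chaining estimate.** Let $t=(q+2)/2$, so that $2<t<q$. We show that every $w\in H_0^1(\Omega)$ satisfies

$$\sum_{T\in\mathcal A}\ \max_{j:\,T\in\mathcal S_j}|P_jw|_T^t\lesssim\|w\|_a^t.\tag{27}$$

Assume $\|w\|_a=1$. The numbers $\sigma_j=\|P_jw\|_a^2\in[0,1]$ are nondecreasing, and $\|P_jw-P_iw\|_a^2=\sigma_j-\sigma_i$ for $i\le j$.

For $n\ge0$, let $\pi_n(j)$ be the least $i$ with $\lfloor2^n\sigma_i\rfloor=\lfloor2^n\sigma_j\rfloor$. Then $\pi_n(j)\le\pi_{n+1}(j)\le j$, and

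$$P_jw=\sum_{n\ge0}w_{n,j},\qquad w_{0,j}=P_{\pi_0(j)}w,\qquad w_{n,j}=P_{\pi_n(j)}w-P_{\pi_{n-1}(j)}w\quad(n\ge1).$$

The sum has finitely many nonzero terms. Also $w_{n,j}\in V(\mathcal S_{\pi_n(j)})$ and $\|w_{n,j}\|_a^2\le2^{1-n}$. By (16) and (12), the sum of $|w_{n,j}|_T^2$ over all $T\in\mathbb F$ contained in elements of $\mathcal S_{\pi_n(j)}$ is at most $C2^{-n}$. These simplices include all elements of $\mathcal S_j$.

For fixed $n$, the pair $(\pi_n(j),w_{n,j})$ depends only on $\lfloor2^n\sigma_j\rfloor$, so it takes at most $2^n+1$ values. Hence

$$\Big(\sum_{T\in\mathcal A}\max_{j:\,T\in\mathcal S_j}|w_{n,j}|_T^t\Big)^{1/t}\lesssim2^{n/t-n/2}.$$

Since $t>2$, these bounds are summable in $n$, and Minkowski's inequality gives (27).

**2) Proof of i).** In this step constants may depend on $C_F$. By Hölder's inequality, $F=a(w,\cdot)$ for some $w$ with $\|w\|_a\lesssim1$. By (13),

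$$|F(z_T)|=|a(P_{j(T)}w,\psi_T)|\lesssim\sum_{K\in\mathcal S_{j(T)},\ K\cap T\ne\emptyset}|P_{j(T)}w|_K.$$

A given $K$ occurs here for boundedly many $T$, because these $T$ touch $K$ and have comparable size. So (27) gives

$$\sum_{T\in\mathcal A}|F(z_T)|^t\lesssim1.\tag{28}$$

We next bound each term. Lemma 8 i) and (26) give

$$N_T(\Lambda\rho)^2\le C\big(N_T(\rho)^2-N_T(\Lambda\rho)^2\big)\qquad(\rho\ge h_T).$$

Rearranging and iterating, we find $\beta\in(0,1/2]$, independent of $F$, with $N_T(\rho)\lesssim(h_T/\rho)^\beta$ for all $\rho>0$.

Split $G$ into its parts inside and outside $B(x_T,\rho)$, where $\rho=\sqrt{rh_T}$. Hölder's inequality gives

$$|F(z_T)|\lesssim(\rho/r)^{1/2}+N_T(\rho)\lesssim(h_T/r)^{\beta/2}\tag{29}$$

when $h_T\le r$. When $h_T>r$, the final bound in (29) follows from $|F(z_T)|\lesssim1$.

Put $\gamma=\beta(q-t)/(2q)$. By (29),

$$\big((r/h_T)^\gamma|F(z_T)|\big)^q\lesssim|F(z_T)|^t,$$

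and i) follows from (28).

**3) Proof of ii).** Let $W_n$ be the supremum over $Q\in\mathcal D_n$ of the $q$th root of the sum in ii). Since $\mathcal A$ is finite, $W_n=0$ for large $n$.

Fix $\varepsilon\in(0,1)$ and $Q\in\mathcal D_n$, and put $r=r_{n+1}$. Take a grid of cubes of diameter $\varepsilon r$. For each pair $Q',Q''$ of its cubes within distance $r_n$ of $Q$, define

$$F(v)=r^{d/2-1}\big(\bar v_{Q'}-\bar v_{Q''}\big),$$

where the bars denote means. Let $\mathcal F_Q$ be this family. By Poincaré's inequality on a ball containing all these cubes, each $F\in\mathcal F_Q$ has scale $r_n$. Both $\#\mathcal F_Q$ and the constants $C_F$ are bounded in terms of $\varepsilon$, uniformly in $n$ and $Q$.

Let $x_T\in Q$ and $h_T\le r$, and let $U$ be the annulus of Lemma 8. The grid cubes that meet $U$ are within distance $r_n$ of $Q$ and miss $B(x_T,r)$. Poincaré's inequality on each of them gives

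$$r^{-1}\min_c\|z_T-c\|_U\le C\varepsilon N_T(r)+C\max_{F\in\mathcal F_Q}|F(z_T)|,$$

with $C$ independent of $\varepsilon$. Insert this into Lemma 8 i), use $\|\nabla z_T\|_U\le N_T(r)$, and apply Young's inequality:

$$N_T(r_n)\le C\sqrt\varepsilon\,N_T(r_{n+1})+C\varepsilon^{-1/2}\max_{F\in\mathcal F_Q}|F(z_T)|.\tag{30}$$

The family $\mathcal F_Q$ does not depend on $T$ or $j(T)$, so i) applies to each of its members. Multiply (30) by $(r_n/h_T)^\gamma$ and take the $\ell_q$-norm over $T$. The cube $Q$ consists of $\Lambda^d$ cubes of $\mathcal D_{n+1}$, and the boundedly many $T$ with $x_T\in Q$ and $r_{n+1}<h_T\le r_n$ contribute $O(1)$. We obtain

$$W_n\le C\sqrt\varepsilon\,\Lambda^{\gamma+d/q}\,W_{n+1}+C_\varepsilon.$$

Fix $\varepsilon$ so that the coefficient of $W_{n+1}$ is at most $1/2$. Downward induction on $n$ gives $W_n\le2C_\varepsilon$ for all $n$. ∎

## Appendix F. Proof of Proposition 5

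i) Let $g(T)=n$. Since $\mathcal U_n$ and $\mathcal U_{n+1}$ are conforming, $x_T$ is not a vertex of $\mathcal U_n$, and every $T'\in\mathcal U_n$ containing $x_T$ has $x_{T'}=x_T$.

Suppose that $\mathcal T\in\mathbb T$ and $T\in\mathcal B(\mathcal T)$. The parent of $T$ is then in $\mathcal B(\mathcal T)$, and $x_T$ is a vertex of $\mathcal T$. If some $T'$ as above were not bisected, it would lie in an element $K\in\mathcal T$ of generation at most $n$. By conformity, $x_T$ would be a vertex of $K$ and hence of $\mathcal U_n$, a contradiction.

Conversely, let $\mathcal B$ have the stated property, and bisect its members in order of generation. When generation $n$ is reached, the members of that generation are elements of the current mesh. Those with a common bisection point are all the elements of the current mesh around one edge. Bisecting them together preserves conformity.

ii) Let $H$ be the continuous piecewise linear function whose value at a vertex is the largest $h_K$ among the elements containing it. Then $H\simeq h_K$ on each element $K$, and $|\nabla H|\lesssim1$. Since $\Omega$ is a Lipschitz domain, $|H(x)-H(x')|\lesssim|x-x'|$ on $\overline\Omega$. Apply this to $x_T$ and the point of $K$ nearest to it. ∎
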